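\documentclass{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage{mathptmx}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cur}[1]{\mathcal{#1}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Hyp}{\mathrm{Hyp}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rk}{rk}

\title{A Torelli theorem for Gauss--Manin isocrystals}
\author{Claude}
\date{Autonomous unpublished manuscript}

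\begin{document}

\begin{abstract} We prove an isogeny theorem for hypersurfaces of general type and dimension at least three over finitely generated fields of large characteristic. Outside a proper closed subset of moduli, which is defined over $\Z$, a non-isotrivial family of such hypersurfaces is determined up to Frobenius twist by its Gauss--Manin $F$-isocrystal, and even by the zeta functions of its fibres. No ordinarity hypothesis is needed. We deduce Shafarevich finiteness for these families and, in odd dimension, the Tate conjecture for all their products.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A smooth and proper family of complex varieties gives a variation of Hodge structure on its base, and one expects to recover a good deal of the family from it. Berthelot's conjecture \cite{Ber86} supplies the corresponding object in characteristic $p$, an overconvergent $F$-isocrystal. Lazda \cite{Laz16} compared the various forms of the conjecture and proved one of them for projective families, and Qin \cite{Qin26} has recently proved it for all smooth and proper morphisms. With existence settled, one can ask whether this isocrystal determines the family. Over a finite field the question is a concrete one, because overconvergence implies that the isocrystal is determined, up to semisimplification, by the zeta functions of the fibres. For abelian schemes the answer is the isogeny theorem of Zarhin and de Jong. For most other families, even the existence of an algebraic correspondence accounting for an equality of zeta functions is an open case of the Tate conjecture.

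The purpose of this article is to answer the question for hypersurfaces of general type. Fix $n\geq 3$ and $d\geq n+3$. We construct an integer $N$ and a dense open subscheme $U$ of the space, over $\Z$, of smooth hypersurfaces of degree $d$ in $\PP^{n+1}$, with the following property (Theorem \ref{torelli}). \emph{Let $K$ be any finitely generated field of characteristic $p>N$, and $X\in U(K)$ a non-isotrivial hypersurface. Then the geometric monodromy group of $X$ contains the full symplectic or special orthogonal group, and any smooth hypersurface over $K$ of the same degree and dimension with the same $\ell$-adic or rigid cohomology is a Frobenius twist of $X$.} The main case is that of a global function field, when $X$ moves in only one direction in moduli. It follows that only finitely many such $X$, up to Frobenius twist, have good reduction outside a given finite set of places (Corollary \ref{shaf}). For odd $n$ it also follows that all products of such hypersurfaces satisfy the Tate conjecture (Corollary \ref{tate}).

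These results come from a more general one. For families whose Hodge numbers are large compared with the dimension of the base, drops of monodromy and coincidences of big monodromy representations in large characteristic are all accounted for by finitely many subvarieties in characteristic zero (Theorems \ref{mono} and \ref{isog}). Like Urbanik \cite{Urb22}, who treated ordinary cycle loci, we use jets to carry the Ax--Schanuel theorem over to large characteristic. The obstacle is that a sub-isocrystal, or an isogeny of $F$-crystals, does not reduce modulo $p$ to anything like a substructure or an isomorphism of variations of Hodge structure. What survives is an inequality: by Mazur's theorem one gets a horizontal subbundle that meets the Hodge filtration at least as much as a Hodge substructure would. We show that this weak condition already has such large codimension that no arc through a very general point can satisfy it. In \S\S\ref{push}--\ref{known} we fix the setting and recall what we need, the codimension estimates are in \S\ref{stab}, and the theorems are deduced in \S\ref{main}.

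The method has its limits. It says nothing about small primes or about isotrivial families, and we make neither $N$ nor $U$ explicit. Some exceptional set is unavoidable, as Remark \ref{example} shows.

\subsection*{Notations and conventions}

The letter $K$ denotes a finitely generated field of characteristic $p>2$, we put $k=\overline{\F}_p$, and $\ell\neq p$ is a prime. A model of $K$ is a smooth, affine, geometrically connected variety $B$ over a finite field with function field $K$; we shrink models freely. The geometric Galois group of $K$ is the absolute Galois group of $Kk$. We write $X^{(p^a)}$ for the pullback of a $K$-variety along the $p^a$-power map, and $\Fr$ for the bijection of $S(\overline{K})$ induced by the $p$-power map, for $S$ of finite type over $\Z$.

A point $x\in S(K)$ is non-constant if its image is not a closed point, and separable if the differential of $x:B\rightarrow S_{\F_p}$ is not identically zero. Every non-constant point is $\Fr^a(x_0)$ for some separable $x_0\in S(K)$ and $a\geq0$, and the two points have the same image in $S$. A hypersurface is non-isotrivial if over $\overline{K}$ it is not projectively equivalent to one defined over $k$. Monodromy groups are always Zariski closures, and for a singular variety they are computed on its smooth locus.

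\section{Push-forwards and their monodromy}\label{push}

Let $S$ be a separated scheme of finite type over $\Z$, and $\pi:\cur{X}\rightarrow S$ a smooth, projective, polarised family with geometrically connected fibres of dimension $n$. We only consider primitive cohomology in degree $n$. On $S(\CC)$ this is a polarised variation of Hodge structure $V$, and we assume that its rank $b$ and Hodge numbers $h_q=h^{n-q,q}$ are constant.

Let $H$ be a fibre of $V_\CC$. For $n$ odd put $G=\mathrm{Sp}(H)$, with Lie algebra $\g=\Sym^2H$. For $n$ even put $G=\mathrm{SO}(H)$, with $\g=\wedge^2H$. Let $\check{D}$ be the $G$-orbit of the Hodge flag. An irreducible subvariety of $S_\Q$ has \emph{big monodromy} if the monodromy group of $V$ on one, equivalently on each, of its complex components contains $G$. Similarly, $x\in S(K)$ has big monodromy if the geometric monodromy group of the $\ell$-adic cohomology $H_\ell(x)$ of $\cur{X}_x$ contains the symplectic or special orthogonal group.

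\begin{definition} The family $\pi$ is \emph{admissible} if:
\begin{enumerate}
\item $n\geq3$, $h_0\geq n+1$ and $h_1\geq\max(\dim S_\Q,19n^2)$;
\item $V$ has infinite monodromy on every irreducible subvariety of $S_\CC$ of positive dimension.
\end{enumerate}
\end{definition}

By the theorem of the fixed part, the second condition holds if the period map has discrete fibres.

A \emph{stratum} of $S$ is an integral, affine, locally closed subscheme $Z$, smooth over $\Z[1/2]$, over which the Hodge and de Rham cohomology sheaves of $\pi$ are locally free, the Hodge spectral sequence degenerates, and the hard Lefschetz maps are isomorphisms in both theories. Strata of $S\times S$ are defined in the same way, using both pullbacks of $\pi$. Every integral subscheme flat over $\Z$ has a dense open subscheme which is a stratum. By Noetherian induction, $S[1/N]$ is for some $N$ a finite disjoint union of strata, and we may require of these any property that can be achieved by shrinking.

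On a stratum, primitive de Rham cohomology is a vector bundle $\cur{H}$ with its Gauss--Manin connection and Hodge filtration, of weight $w=n$. We let $\cur{G}$ be $\Sym^2\cur{H}$ or $\wedge^2\cur{H}$ according as $n$ is odd or even, of weight $w=2n$. Modulo $p$ these underlie locally free $F$-crystals. For $x:B\rightarrow Z$ we write $E_x$ for the $F$-isocrystal on $B$ obtained from $\cur{H}$ by pullback.

\begin{theorem}\label{facts} Let $B$ be a model of $K$, and let $x,y$ be morphisms from $B$ to strata of $S$.
\begin{enumerate}
\item \emph{(\cite[Th\'eor\`eme 5]{Ber86}, \cite[\S6]{Laz16}, \cite{KM74})} The $F$-isocrystal $E_x$ is overconvergent. Its Frobenius polynomials at closed points are those of $H_\ell(x)$.
\item \emph{(\cite{Del80}, \cite{Cre92}, \cite{DAd20})} The geometric monodromy groups of the overconvergent isocrystal $E_x$ and of $H_\ell(x)$ become connected on a finite \'etale cover of $B$. They are then semisimple and of the same dimension.
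\item \emph{(\cite[Appendix]{Abe18})} If $E_x$ and $E_y$ have the same Frobenius polynomials at all closed points, then their semisimplifications are isomorphic as overconvergent $F$-isocrystals.
\end{enumerate}
\end{theorem}

In particular, having big monodromy does not depend on $\ell$. Part (3) is usually stated after extending scalars to $\overline{\Q}_p$. We use it for the $p$-power Frobenius and $\Q_p$-coefficients, which is equivalent because the formation of $\mathrm{Hom}$ commutes with this extension.

Let $W=F^0\supset\dots\supset F^{w+1}=0$ be a filtered vector space of weight $w$. For a subspace $\Lambda\subset W$ define
$$ \deg\Lambda=\sum_{i\geq1}\dim(\Lambda\cap F^i)-\frac{w}{2}\dim\Lambda.
$$
This is the sum of $i-w/2$ over the jumps $i$ of the induced filtration, counted with multiplicity. The degree of a quotient is defined in the same way from the quotient filtration, so degrees are additive. By Hodge symmetry, the fibres of $\cur{H}$ and $\cur{G}$ have degree zero.

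\begin{lemma}\label{mazur} Let $B$ be a smooth, connected, affine $k$-variety, and let $x,y$ be morphisms from $B$ to strata of $S$.
\begin{enumerate}
\item Let $\cur{W}$ be $\cur{H}$ or $\cur{G}$. Suppose that the $F$-isocrystal attached to $x^*\cur{W}$ has a subobject of rank $r$ whose slopes at every closed point have sum at least $rw/2$. Then the generic fibre of $x^*\cur{W}$ has a horizontal subspace of dimension $r$ and non-negative degree.
\item If there is a non-zero morphism $E_x\rightarrow E_y$ of $F$-isocrystals, then there is a non-zero horizontal map $x^*\cur{H}\rightarrow y^*\cur{H}$ carrying $F^i$ into $F^i$ for all $i$.
\end{enumerate}
\end{lemma}

\begin{proof} Let $(M_c,\Phi)$ be the fibre of the crystal attached to $x^*\cur{H}$ at a point $c\in B(k)$. It has bases $(e_j)$ and $(e_j')$ with $\Phi e_j=p^{a_j}e'_j$. By Mazur's theorem \cite[Theorem 8.26]{BO78}, $F^i$ is spanned by the reductions of those $e_j$ with $a_j\geq i$. This description passes to symmetric and exterior squares, so for either choice of $\cur{W}$ we have
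\begin{equation}\label{div} v\in M_c,\quad \Phi v\in p^iM_c\quad\Longrightarrow\quad (v\bmod p)\in F^i.
\end{equation}

Now evaluate the crystals on a smooth formal lift $\mathrm{Spf}(A)$ of $B$ to $W(k)$. In (1) we get a projective $A$-module $M$ with connection and a horizontal submodule $M'\subset M[1/p]$. After shrinking $B$, the intersection $M'\cap M$ is a direct summand of $M$, and its reduction $\Lambda$ is a horizontal subbundle of $x^*\cur{W}$ of rank $r$. Its fibre at $c$ comes from a $\Phi$-stable direct summand of $M_c$. By the theory of elementary divisors this summand has a basis $(v_j)$ with $p^{m_j}$ dividing $\Phi v_j$, where $\sum m_j$ is the sum of its slopes. By \eqref{div}, $\sum_{i\geq1}\dim(\Lambda_c\cap F^i)\geq\sum m_j\geq rw/2$. This holds for every $c$, and hence at the generic point.

In (2), multiply the morphism by the power of $p$ which makes it integral and non-zero modulo $p$. Its reduction is horizontal, and by \eqref{div} and the description of $F^i$ it preserves the filtration at every closed point.
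\end{proof}

\section{Versions of the Torelli problem}

There are several senses in which two smooth hypersurfaces $X,Y\subset\PP^{n+1}_K$ of degree $d$ might be said to agree. We list them from the strongest to the weakest.

\begin{itemize}
\item[(F)] They are \emph{Frobenius twists} of each other: for some $a\geq0$, either $Y\cong X^{(p^a)}$ or $X\cong Y^{(p^a)}$ over $K$.
\item[(I)] Their primitive Gauss--Manin $F$-isocrystals are isomorphic on some model of $K$.
\item[(Z)] The fibres $X_v$ and $Y_v$ have the same zeta function at every closed point $v$ of some model of $K$.
\item[(G)] Their primitive $\ell$-adic cohomology groups are isomorphic as representations of some open subgroup of the geometric Galois group of $K$.
\end{itemize}

An $F$-isocrystal is isomorphic to its Frobenius pullback, so (F) implies (I). The trace formula shows that (I) implies (Z). Chebotarev's theorem and the geometric semisimplicity of pure sheaves \cite[3.4.1]{Del80} show that (Z) implies (G). The Torelli problem is to reverse these implications. For a general family $\pi$, we will call $x,y\in S(K)$ \emph{isogenous} if $H_\ell(x)$ and $H_\ell(y)$ satisfy (G). This relation is unchanged if either point is replaced by its image under $\Fr$.

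\begin{remark}\label{example} Condition (Z) does not imply (F) for all non-isotrivial hypersurfaces. Let $q\equiv1\bmod d$ be a power of $p$. Let $f$ and $g$ be smooth, non-isotrivial, indecomposable forms of degree $d$ in disjoint sets of variables of different sizes, and define $X$ by $f+g$ and $Y$ by $f^{(q)}+g$. Over a finite field, the number of solutions of $f=a$ depends only on $a$ modulo $d$th powers, and equals the number of solutions of $f^{(q)}=a^q$. Hence (Z) holds. On the other hand, the decomposition of a form into indecomposable summands is unique \cite{Har75}, so (F) would force $f$ or $g$ to be isotrivial.
\end{remark}

\section{Previously known results}\label{known}

Abelian varieties over function fields with isomorphic Tate modules, or isomorphic Dieudonn\'e isocrystals, are isogenous, by Zarhin \cite{Zar75} and de Jong \cite{dJ98}. Over number fields, Lawrence and Venkatesh \cite{LV20} showed that hypersurfaces of large degree and dimension with good reduction outside a fixed set are not Zariski dense in moduli. The idea of bounding the codimension of the flags in special position with respect to a subspace, and then applying the Ax--Schanuel theorem, is theirs.

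Over $\CC$, Baldi, Klingler and Ullmo \cite{BKU24} proved finiteness of the positive dimensional Hodge locus in level at least three. The work closest to ours is that of Urbanik \cite{Urb22}. He used jets of period maps over rings of integers to prove the non-density of the \emph{ordinary} algebraic cycle loci in all the fibres together. Theorem \ref{mono} removes the ordinarity condition, under a stronger hypothesis on the Hodge numbers.

We now state the results from characteristic zero that we will use. The first is Donagi's generic Torelli theorem in its variational form. None of his exceptional cases has $d\geq n+3\geq6$.

\begin{theorem}[\cite{Don83}, see also \cite{Voi03}, \S6.3 and \cite{Voi22}]\label{donagi} Let $d\geq n+3\geq6$. Let $\iota:\Delta\rightarrow\Delta'$ be a biholomorphism between bases of locally universal families of smooth complex hypersurfaces of degree $d$ and dimension $n$, under which the primitive rational variations of Hodge structure are isomorphic. Then the fibres at $t$ and $\iota(t)$ are projectively equivalent for general $t$.
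\end{theorem}

The second is the Ax--Schanuel theorem of Bakker and Tsimerman, applied to a subvariety of the form $Z\times Y$.

\begin{theorem}[\cite{BT19}, Theorem 1.1]\label{as} Let $Z$ be a smooth connected complex variety with a polarised integral variation of Hodge structure, with connected monodromy group $G_Z$. Let $\check{D}_Z$ be the $G_Z$-orbit of the Hodge flag. Let $A\subset Z$ be an irreducible analytic germ of positive dimension which the local period map sends into an algebraic subvariety $Y\subset\check{D}_Z$ of codimension at least $\dim Z$. Then $A$ lies in a proper weakly special subvariety. In particular, the connected monodromy group of the Zariski closure of $A$ is strictly smaller than $G_Z$.
\end{theorem}

Next, let $L/\CC$ be a field extension, and consider complex vector spaces $W$ with a filtration on $W\otimes L$ of degree zero. Such an object is \emph{semistable} if every complex subspace has degree $\leq0$, and \emph{stable} if every complex subspace other than $0$ and $W$ has degree $<0$. Here a filtration of weight $w$ is reindexed by $2i-w$, so that weights play no role.

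\begin{theorem}[\cite{FW94}, \cite{Tot96}; see \cite{DOR10}, Chapters I and IV]\label{fw} The semistable objects form a neutral Tannakian category over $\CC$, whose subobjects are the subspaces of degree zero. The filtration on an object is split by a cocharacter, defined over $L$, of its Tannakian group.
\end{theorem}

Finally, we need a criterion of Kostant and Zarhin.

\begin{theorem}[\cite{Kat90}, Theorem 1.2]\label{kz} An irreducible semisimple Lie subalgebra of $\mathfrak{gl}_b(\CC)$ which contains $\mathrm{diag}(1,0,\dots,0,-1)$ is $\mathfrak{sl}_b$ or a conjugate of $\mathfrak{so}_b$ or $\mathfrak{sp}_b$.
\end{theorem}

\section{Stability along arcs}\label{stab}

From now on $\pi$ is admissible, and $L=\CC(\!(t)\!)$. By the \emph{codimension} of a point of $\check{D}^r(L)$ we mean that of the smallest complex subvariety of $\check{D}^r$ containing it. We begin by showing that arcs give points of small codimension.

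\begin{lemma}\label{arc} Let $r\in\{1,2\}$, and let $Z\subset S_\CC^r$ be smooth and connected. Suppose that the sum of the $r$ pullbacks of $V$ has connected monodromy group $G^r$. Let $\gamma\in Z(\CC[\![t]\!])$ be centred at a Hodge generic point, and have non-constant projection to each factor. Then the Hodge filtration along $\gamma$, written in a horizontal basis, is a point of $\check{D}^r(L)$ of codimension less than $\dim Z$.
\end{lemma}

\begin{proof} The analytic functions vanishing on $\gamma$ form a prime ideal. It defines an irreducible germ $A$ of positive dimension, and the period map sends $A$ into any subvariety of $\check{D}^r$ containing our point. The Zariski closure $Z'$ of $A$ contains a Hodge generic point of $Z$, so it has the same generic Mumford--Tate group as $Z$. By \cite[Theorem 1]{And92} its connected monodromy group is therefore normal in $G^r$. Each projection of $Z'$ has positive dimension, so by admissibility this group has non-trivial image in each factor. As $\g$ is simple, the group is all of $G^r$. Now apply Theorem \ref{as}.
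\end{proof}

\begin{lemma}\label{std} If $F\in\check{D}(L)$ has codimension less than $h_1$, then $(H,F)$ is stable.
\end{lemma}

\begin{proof} Suppose that $0\neq\Lambda\neq H$ is a complex subspace with $\deg\Lambda\geq0$. Since $\Lambda^\perp$ is dual to $H/\Lambda$, it has the same degree as $\Lambda$, so we may assume that $\dim\Lambda\leq b/2$. Let $Y\subset\check{D}$ be the smallest complex subvariety containing $F$. We may replace $F$ by a general complex point of $Y$, as this does not change the numbers $\dim(\Lambda\cap F^i)$.

Fix $i$, and put $P=\Lambda\cap F^i$ and $Q=(\Lambda+F^i)^\perp$. Their dimensions are
$$\alpha=\#\{\text{jumps of }\Lambda\text{ which are }\geq i\},\qquad \beta=\#\{\text{jumps of }H/\Lambda\text{ which are }<i\}.$$
Since $\dim(\Lambda\cap F^i)$ is constant on $Y$ near $F$, any $\xi\in\g$ tangent to $Y$ at $F$ satisfies $\xi(P)\subset\Lambda+F^i$. Thus $\codim Y$ is at least the rank of the map $\g\rightarrow(P\otimes Q)^\vee$, which is the dimension of the image of $P\otimes Q$ in $\Sym^2H$ or $\wedge^2H$. The kernel of the map to $\Sym^2H$ is $\wedge^2(P\cap Q)$, and that of the map to $\wedge^2H$ is $\Sym^2(P\cap Q)$. Hence
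$$ \codim Y\geq\psi(\alpha,\beta):=\alpha\beta-\tfrac12\mu(\mu+1),\qquad \mu=\min(\alpha,\beta).
$$
The function $\psi$ is non-decreasing in each variable.

Let $f=\sum_{q<n/2}h_q$. As $n\geq3$ we have
$$ b/2\geq f\geq h_0+h_1\geq h_1+n+1,\qquad f\geq19n^2.
$$
Let $c$ and $a$ be the numbers of jumps of $\Lambda$ that are $<n/2$ and $>n/2$ respectively. A jump other than $n/2$ differs from it by at least $1/2$ and at most $n/2$. So $\deg\Lambda\geq0$ gives $c\leq na$, and also shows that some jump of $\Lambda$ is $\geq n/2$. There are three cases.
\begin{itemize}
\item If $c\leq n$, take $i=\lceil n/2\rceil$. Then $\alpha\geq1$ and $\beta=f-c\geq f-n$, so $\psi\geq f-n-1\geq h_1$.
\item If $n<c\leq f/3$, take the same $i$. Then $\alpha\geq2$ and $\beta\geq2f/3$, so $\psi\geq4f/3-3\geq h_1$.
\item If $c>f/3$, take $i=\lfloor n/2\rfloor+1$. Then $\alpha=a\geq f/(3n)$. Since $\deg(H/\Lambda)\leq0$, at most $n\beta$ jumps of $H/\Lambda$ exceed $n/2$, and so $\beta\geq\dim(H/\Lambda)/(n+1)\geq f/(3n)$. Therefore $\mu\geq f/(3n)\geq6n+1$, and $\psi\geq\mu(\mu-1)/2\geq f\geq h_1$.
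\end{itemize}
In each case $\codim Y\geq h_1$, which is a contradiction.
\end{proof}

\begin{lemma}\label{adj} If $F\in\check{D}(L)$ has codimension less than $h_1$, then $(\g,F)$ is stable.
\end{lemma}

\begin{proof} By Lemma \ref{std} and Theorem \ref{fw}, $(H,F)$ has a Tannakian group $G'$, which acts irreducibly on $H$ and preserves the pairing. On a representation of its component group the filtration is trivial, since it is split by a cocharacter, and an object with trivial filtration is a sum of unit objects. So $G'$ is connected. It is therefore a semisimple subgroup of $G$. It is enough to show that its Lie algebra $\g'$ is $\g$, for then $\g$ is a simple object.

Over $\overline{L}$, the cocharacter splitting $F$ is $G'$-conjugate to one defined over $\CC$. The latter grades $H$, $\g$ and $\g'$, and defines a flag $F_0\in\check{D}(\CC)$ whose $G'$-orbit contains $F$. This orbit has codimension $\dim\g^{<0}-\dim\g'^{<0}$. Both Lie algebras are semisimple, so their gradings are symmetric, and we conclude that $\g'^{>0}$ has codimension less than $h_1$ in $\g^{>0}$.

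Suppose that $n$ is odd. For $v\in H^{>0}$, the condition $v^2\in\g'$ consists of fewer than $h_1$ homogeneous equations in $f>h_1$ variables. It has a non-zero solution, and then $v^2\in\g'$ is nilpotent of Jordan type $(2,1,\dots,1)$.

Suppose that $n$ is even, and fix $0\neq v\in F_0^n$. For $u\in F^1_0$ we have $u\perp v$ and $v\wedge u\in\g^{>0}$. Those $u$ with $v\wedge u\in\g'$ form a subspace of dimension greater than $b-h_0-h_1\geq b/2$, so one of them is not isotropic. For this $u$, the element $v\wedge u$ is nilpotent of Jordan type $(3,1,\dots,1)$.

In both cases the Jacobson--Morozov theorem gives an element of $\g'$ conjugate to $\mathrm{diag}(1,0,\dots,0,-1)$. The pairing on $H$ is the only $\g'$-invariant one up to scalars, so Theorem \ref{kz} gives $\g'=\g$.
\end{proof}

We can now pass to characteristic $p$. Call a filtered bundle with connection of degree zero \emph{stable} if every horizontal subspace of its generic fibre, other than zero and the whole space, has negative degree.

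\begin{proposition}\label{spread} In the following, $B$ ranges over all smooth connected varieties over algebraically closed fields.
\begin{enumerate}
\item Let $Z$ be a stratum of $S$ such that $Z_\Q$ has big monodromy. After shrinking $Z$, the bundles $x^*\cur{H}$ and $x^*\cur{G}$ are stable for every $x:B\rightarrow Z$ with $dx\neq0$.
\item Let $Z$ be a stratum of $S\times S$ on whose complex components the connected monodromy group is $G\times G$. After shrinking $Z$, there is no $(x,y):B\rightarrow Z$ with $dx\neq0$ and $dy\neq0$ for which $x^*\cur{H}$ and $y^*\cur{H}$ are generically isomorphic as filtered bundles with connection.
\end{enumerate}
\end{proposition}

\begin{proof} (1) Let $\cur{W}$ be $\cur{H}$ or $\cur{G}$. For a ring $R$ and $m\geq1$, the derivation $t\partial_t$ acts on $R[t]/(t^{m+1})$, and hence through the connection on the pullback of $\cur{W}$ along any $\gamma\in Z(R[t]/(t^{m+1}))$. Let $J_m(R)$ be the set of the following data:
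\begin{itemize}
\item a jet $\gamma$ whose first derivative is nowhere zero on $\mathrm{Spec}(R)$;
\item a subbundle $\Lambda\subset\gamma^*\cur{W}$, stable under $t\partial_t$, with $0<\rk\Lambda<\rk\cur{W}$;
\item subbundles $\Lambda^i$ of $\gamma^*\cur{W}$ contained in $\Lambda\cap F^i$, for $1\leq i\leq w$, with $\sum\rk\Lambda^i\geq(w/2)\rk\Lambda$.
\end{itemize}
These are locally closed conditions in Weil restrictions of Grassmann bundles, so $J_m$ is a scheme of finite type over $Z$. Truncation gives maps $J_{m+1}\rightarrow J_m$.

Suppose that every $J_m$ dominates $Z$. The images are constructible, so some Hodge generic point $s\in Z(\CC)$ lies in all of them. A countable inverse system of non-empty schemes of finite type over $\CC$ has a compatible system of complex points, because $\CC$ is uncountable. We thus obtain the same data over a non-constant arc $\gamma\in Z(\CC[\![t]\!])$ centred at $s$. The subbundle $\Lambda$ is saturated and stable under $t\partial_t$, hence under $\partial_t$, so in a horizontal basis it comes from a complex subspace. That subspace has non-negative degree. This contradicts Lemmas \ref{arc}, \ref{std} and \ref{adj}, since $\dim Z_\Q\leq h_1$.

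We may therefore shrink $Z$ so that some $J_m$ is empty, for both choices of $\cur{W}$. Suppose that $x^*\cur{W}$ had a horizontal subspace $\Lambda$ violating stability. On a dense open subset of $B$, both $\Lambda$ and the $\Lambda\cap F^i$ would be subbundles. Pulling them back along an $m$-jet of this open set whose derivative is not killed by $dx$ would give a point of $J_m$.

(2) Now let $J_m$ classify jets of $Z$ both of whose projections to $S$ have nowhere zero derivative, together with an isomorphism between the two pullbacks of $\cur{H}$ which identifies the filtrations and commutes with $t\partial_t$. If every $J_m$ dominated $Z$, we would obtain as before an arc satisfying the hypotheses of Lemma \ref{arc}, along which the two flags satisfy $F_2=u(F_1)$ for a constant $u\in\mathrm{GL}(H)$. The point $(F_1,F_2)$ would then have codimension at least $\dim\check{D}$. But $\check{D}$ maps onto a variety of isotropic $f$-planes, so
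$$ \dim\check{D}\geq\tfrac12f(f-1)\geq2h_1\geq\dim Z_\Q,
$$
contradicting Lemma \ref{arc}. We conclude as in (1), using a tangent vector of $B$ killed by neither $dx$ nor $dy$.
\end{proof}

\section{Main results}\label{main}

Write $S[1/N]$ as a finite disjoint union of strata, and call a stratum big if its generic fibre has big monodromy. We require the big strata to satisfy the conclusion of Proposition \ref{spread}(1). We require the others to carry no point $x\in Z(K)$ with big monodromy. This can be arranged by shrinking, because the geometric monodromy groups on almost all fibres of $Z$ over $\Z$ agree with those on the generic fibre \cite[Theorem 8.18.2]{Kat90}.

\begin{theorem}\label{mono} Let $\pi$ be admissible and $p>N$. Then a non-constant point $x\in S(K)$ has big monodromy if and only if it lies in a big stratum.
\end{theorem}

\begin{proof} Let $x$ lie in a big stratum. We may assume that $x$ is separable. This remains so on a finite \'etale cover of a model $B$, so by Theorem \ref{facts}(2) we may also assume that the geometric monodromy group of $E_x$ is connected and semisimple.

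Let $\g(E_x)\subset\cur{E}nd(E_x)$ be the $F$-isocrystal of endomorphisms which are skew for the pairing. It is the $n$th Tate twist of the one attached to $x^*\cur{G}$. The Lie algebra of the geometric monodromy group is a sub-isocrystal $\mathfrak{h}\subset\g(E_x)$. The corresponding Lie algebra for $F^*E_x$ is contained in $F^*\mathfrak{h}$, and has the same rank because $F^*E_x\cong E_x$. Hence $\mathfrak{h}$ is stable under Frobenius. The trace form is non-degenerate on $\mathfrak{h}$, so its slopes at each point have sum zero. Since $x^*\cur{G}$ is stable on $B_k$, Lemma \ref{mazur}(1) shows that $\mathfrak{h}$ is $0$ or $\g(E_x)$.

If $\mathfrak{h}=0$, then on $B_k$ the $F$-isocrystal $\g(E_x)$ is pulled back from $k$. It is self-dual and of rank greater than one, so by the Dieudonn\'e--Manin theorem it is a direct sum of two non-zero subobjects. For one of these the sum of the slopes is non-negative, and Lemma \ref{mazur}(1) again contradicts stability. Thus $\mathfrak{h}=\g(E_x)$, and Theorem \ref{facts}(2) finishes the proof.
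\end{proof}

\begin{lemma}\label{lattice} Let $p>N$, and let $x,y\in S(K)$ be separable, isogenous, and of big monodromy. Then on a model of some finite separable extension of $K$, the bundles $x^*\cur{H}$ and $y^*\cur{H}$ become isomorphic over $k$ as filtered bundles with connection.
\end{lemma}

\begin{proof} After a finite separable extension, the geometric homomorphisms $H_\ell(x)\rightarrow H_\ell(y)$ form a line. It is spanned by an isomorphism which respects the pairings up to a scalar, so the arithmetic Galois group acts on this line through $\pm1$. After a further extension, $H_\ell(x)$ and $H_\ell(y)$ are isomorphic Galois representations. By Theorem \ref{facts}, $E_x$ and $E_y$ are then irreducible and isomorphic.

Lemma \ref{mazur}(2) now gives a non-zero, horizontal, filtered map $u:x^*\cur{H}\rightarrow y^*\cur{H}$. At the generic point we have
$$ 0=\deg\ker u+\deg(x^*\cur{H}/\ker u)\leq\deg\ker u+\deg\operatorname{im}u.
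$$
Both $x$ and $y$ lie in big strata, so both bundles are stable. If $u$ were not generically bijective, both terms on the right would be negative. Hence $u$ is generically bijective, and it identifies the filtrations because the Hodge numbers agree.
\end{proof}

\begin{remark} Separability is essential here. The Frobenius of a crystal is an isogeny from its Frobenius pullback, and is not an isomorphism modulo $p$. The lemma says that this is the only such phenomenon.
\end{remark}

\begin{theorem}\label{isog} Let $\pi$ be admissible. After enlarging $N$, there are finitely many strata $\Gamma_1,\dots,\Gamma_s$ of $S\times S$ with the following properties.
\begin{enumerate}
\item Both projections $\Gamma_j\rightarrow S$ are quasi-finite, and on a finite \'etale cover of $\Gamma_{j,\CC}$ the two pullbacks of $V$ are isomorphic rational variations of Hodge structure.
\item If $p>N$, and $x,y\in S(K)$ are isogenous with big monodromy, then $(x,\Fr^a(y))\in\Gamma_j(\overline{K})$ for some $j$ and some $a\in\Z$.
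\end{enumerate}
\end{theorem}

\begin{proof} Let $Z$ be a stratum of $S\times S$, and let $V_1,V_2$ be the two pullbacks of $V$. There are three possibilities.

(a) One of the $V_i$ does not have big monodromy. As above, after shrinking, $Z$ contains no pair of points that both have big monodromy.

(b) The connected monodromy group of $V_1\oplus V_2$ is $G\times G$. We then shrink $Z$ as in Proposition \ref{spread}(2).

(c) Both $V_i$ have big monodromy, but we are not in case (b). By Goursat's lemma the joint monodromy Lie algebra is the graph of an automorphism of $\g$. Since $b>8$, this automorphism is conjugation by an element of $\mathrm{GL}(H)$. So on each component of a finite \'etale cover, the flat sections of $\cur{H}om(V_1,V_2)$ form a line. By the theorem of the fixed part this line is a rational Hodge structure of weight zero, necessarily of type $(0,0)$, so $V_1\cong V_2$ as variations. On a fibre of either projection both variations therefore have finite monodromy, and by admissibility the fibre is finite. We shrink $Z$ so that both projections are quasi-finite over $\Z$ as well.

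Cover $(S\times S)[1/N]$ by finitely many strata of these kinds, and let the $\Gamma_j$ be those of type (c). In (2), the points $x$ and $y$ are non-constant, so we can write them as Frobenius images of separable points $x_0$ and $y_0$. The pair $(x_0,y_0)$ does not lie in a stratum of type (a), and by Lemma \ref{lattice} it does not lie in one of type (b). Hence it lies in some $\Gamma_j$. Since $\Gamma_j(\overline{K})$ is stable under $\Fr$, the claim follows.
\end{proof}

We now specialise to hypersurfaces. Let $\Hyp$ be the scheme over $\Z$ of smooth hypersurfaces of degree $d$ in $\PP^{n+1}$.

\begin{theorem}\label{torelli} Let $n\geq3$ and $d\geq n+3$. There are an integer $N$ and a dense open $\mathrm{PGL}_{n+2}$-stable subscheme $U\subset\Hyp$, depending only on $n$ and $d$, with the following property. Let $K$ be a finitely generated field of characteristic $p>N$, and let $X\in U(K)$ be non-isotrivial. Then $X$ has big monodromy, and for every $Y\in\Hyp(K)$ the conditions \emph{(F)}, \emph{(I)}, \emph{(Z)} and \emph{(G)} are equivalent.
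\end{theorem}

\begin{proof} The stabilisers in $\mathrm{PGL}_{n+2}$ are finite. By taking slices and using Noetherian induction, we find a finite disjoint union $S_\Q$ of locally closed subvarieties of $\Hyp_\Q$ which meets every geometric orbit in a finite non-empty set. Spread it out to $S\rightarrow\Hyp$. For large $p$, every geometric orbit in characteristic $p$ still meets $S$.

We check that the family over $S$ is admissible. Let $R$ be the Jacobian ring of a smooth complex hypersurface, and $e=\dim S_\Q$. Griffiths' description of the Hodge decomposition \cite[\S6.1]{Voi03} gives
$$ h_0=\binom{d-1}{n+1}\geq n+2,\qquad h_1=\dim R_{2d-n-2},\qquad e=\dim R_d\geq\binom{2n+4}{n+1}-(n+2)^2\geq19n^2.
$$
The Hilbert series $(1+t+\dots+t^{d-2})^{n+2}$ of $R$ is symmetric and unimodal, and $d\leq2d-n-2\leq(n+2)(d-2)/2$. Hence $h_1\geq e$. The period map has discrete fibres, by the infinitesimal Torelli theorem \cite[\S6.3]{Voi03}.

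An irreducible subvariety of $S_\Q$ of dimension $e$ dominates the moduli space, so it has big monodromy \cite{Bea86}. If $\Gamma_{j,\Q}$ has dimension $e$, then both of its projections to the moduli space are dominant, and are local biholomorphisms at a general point. By Theorem \ref{donagi}, the constructible set of points of $\Gamma_j$ at which the two geometric fibres are projectively equivalent then contains a dense open subscheme $\Gamma_j^\circ$. For the other $j$ put $\Gamma_j^\circ=\emptyset$.

Let $T\subset S$ be the closure of the union of the strata which are not big and the first projections of the $\Gamma_j\setminus\Gamma_j^\circ$. Then $\dim T_\Q<e$. Let $U$ be the complement in $\Hyp$ of the closures of $\mathrm{PGL}_{n+2}\cdot T$ and of the locus where the stabiliser group scheme is non-trivial. A general hypersurface has no automorphisms, so $U$ is dense.

Now let $X$ and $Y$ be as in the statement. Over a finite extension of $K$ they are given by points $x$ and $y$ of $S$, with $x$ non-constant and not in $T$. By Theorem \ref{mono}, $X$ has big monodromy. If (G) holds then so does $Y$, and Theorem \ref{isog} places $(x,\Fr^a(y))$ in some $\Gamma_j$, and so in $\Gamma_j^\circ$. Thus (F) holds over $\overline{K}$, with a projective equivalence. The scheme of such equivalences is a torsor under the trivial group, so (F) holds over $K$.
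\end{proof}

This gives the Shafarevich conjecture for hypersurfaces with big monodromy.

\begin{corollary}\label{shaf} Let $n\geq3$, $d\geq n+3$ and $p>\max(N,b+1)$, and let $B$ be a model of $K$. Up to Frobenius twist and isomorphism over $\overline{K}$, there are only finitely many $X\in\Hyp(K)$ with big monodromy and good reduction on $B$. Among them are all the non-isotrivial $X\in U(K)$ with good reduction on $B$, and these form finitely many classes under \emph{(F)}.
\end{corollary}

\begin{proof} Choose $\ell$ to be a primitive root modulo $p$. As $p-1>b$, the order of $\mathrm{GL}_b(\F_\ell)$ is prime to $p$, so every lisse $\Q_\ell$-sheaf of rank $b$ on $B$ is tame on all curves. By Deligne's finiteness theorem \cite[Theorem 1.1]{EK12}, there are only finitely many absolutely irreducible such sheaves up to twist by constant characters. So the hypersurfaces in question form finitely many classes under (G). The first claim now follows from Theorem \ref{isog}, applied to the family $S$ above, since the $\Gamma_j$ are quasi-finite over $S$. The second follows from Theorem \ref{torelli}.
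\end{proof}

\begin{corollary}\label{tate} Let $n\geq3$ be odd, $d\geq n+3$ and $p>N$. If $X_1,\dots,X_r\in U(K)$ are non-isotrivial, then the $\ell$-adic Tate conjecture holds for $X_1\times_K\dots\times_KX_r$ in every codimension.
\end{corollary}

\begin{proof} A relative Frobenius morphism induces isomorphisms on $\ell$-adic cohomology and on rational Chow groups. We may therefore assume that any two of the $X_i$ are either equal or not Frobenius twists of each other. Let $X_1,\dots,X_m$ be the distinct ones.

By Theorem \ref{torelli} and Goursat's lemma, the Lie algebra of their joint geometric monodromy group surjects onto every pair of factors of $\mathfrak{sp}_b^m$. As $\mathfrak{sp}_b$ is simple, it is the whole product. By the first fundamental theorem of invariant theory, the invariant classes in the cohomology of $X_1\times\dots\times X_r$ are then polynomials in the hyperplane classes and the primitive components of the diagonals of equal factors. Each of these components is the class of a diagonal minus a polynomial in hyperplane classes, and so is algebraic.
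\end{proof}

\begin{remark} For even $n$ the same proof works when $r<b$. For larger $r$ the determinant gives a further invariant of $\mathrm{SO}_b$, which we do not know to be algebraic.
\end{remark}

\end{document}
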